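\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,bbm,enumerate}
\usepackage{natbib}

\newcommand{\E}{\mathrm{E}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\Q}{\mathrm{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathbbm{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\title{Weak-type bounds for high-dimensional Euclidean balls\\ via single-site conditioning}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\begin{abstract}
Existing weak-type $(1,1)$ estimates for the centred Hardy--Littlewood maximal operator over Euclidean balls grow polynomially with the dimension $n$. The best of them, $O(\sqrt n\log n)$, loses a factor $\sqrt n$ in passing from the heat semigroup to balls. We remove this loss, showing that the weak-type constants of the ball and heat maximal operators agree up to an absolute factor. It follows that the constant for balls is $O(\log n)$. For dyadic radii we obtain a bound that is independent of $n$, which settles the dyadic case of a question of Stein and Str\"omberg. The proof borrows a device from spatial extreme value theory: an exceedance is decomposed by conditioning on a single contributing site, and the conditional descriptions are recombined using reciprocal weights.
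\end{abstract}

\section{Introduction}
\subsection{Background}

For $f\in L^1(\R^n)$, let $M_rf(x)$ be the average of $|f|$ over the Euclidean ball with centre $x$ and radius $r$, and let $Mf=\sup_{r>0}M_rf$. Our interest lies in the smallest constant $B_n$ for which
\begin{align}
 |\{Mf>\lambda\}|\le B_n\|f\|_1/\lambda,\qquad f\in L^1(\R^n),\quad \lambda>0. \label{eq:weak}
\end{align}
The Vitali covering lemma gives $B_n\le 3^n$. For every $p>1$, on the other hand, the norm of $M$ on $L^p$ is bounded independently of $n$. \citet{SS83}, who give a proof of this theorem of Stein, showed that $B_n=O(n)$ and asked whether $B_n$ is bounded.

The answer must depend on the geometry. For cubes the corresponding constants tend to infinity \citep{Aldaz11}, at least as fast as $n^{1/4}$ \citep{IS13}. For general symmetric convex bodies, \citet{SS83} obtained $O(n\log n)$. \citet{NT10} extended that estimate to a large class of metric measure spaces, within which it is optimal. Their localization theorem also gives $O(\log n)$ when the radii are restricted to powers of two.

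The stronger results for Euclidean balls go through the heat semigroup $P_t$ and its maximal operator $P^*f=\sup_{t>0}P_t|f|$. Write $H_n$ for the best constant in~\eqref{eq:weak} with $P^*$ in place of $M$. The best estimates of which we are aware are those of \citet{SpSt26}, who prove that $H_n=O(\log n)$, and then use the pointwise inequality $Mf\le C\sqrt n\,P^*f$ to obtain $B_n=O(\sqrt n\log n)$. We quote that preprint from memory, and none of our proofs relies on it.

The factor $\sqrt n$ in the pointwise inequality cannot be reduced. We show, however, that it is needed only on a set whose measure satisfies a dimension-free bound. This gives $B_n\le CH_n=O(\log n)$, together with a dimension-free inequality for dyadic radii. We do not decide whether $B_n$ itself is bounded; by our result, this is now equivalent to boundedness of $H_n$.

\subsection{Single-site conditioning: overview}

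Building on \citet{HT04}, \citet{WT19} describe a spatial process that is extreme somewhere through its distributions given an extreme at one site. In each of these distributions, the process is a location--scale transform of a residual that is independent of the level. Mixing over sites counts an event once for each of its exceedances, and dividing by the number of exceedances corrects for this. The same weights appear in the union estimators of \citet{KL83} and \citet{OMC19}.

In our problem the sites are the points $v$ carrying the mass of $f\ge0$. If at each $x$ in a set $E$ some local average $k_{r(x)}*f(x)$ is large, then
\begin{align}
 |E|=\int f(v)\left\{\int_E \frac{k_{r(x)}(x-v)}{k_{r(x)}*f(x)}\dd x\right\}\dd v. \label{eq:idea}
\end{align}
The denominator takes the place of the number of exceedances. Given the site $v$, we write $x=v+|x-v|\theta$, where the residual direction $\theta$ is uniform whatever the radius. Fixing both $v$ and $\theta$ reduces the inner integral to a problem on a ray.

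On a ray the contributions telescope, as in the proof of Doob's inequality, or the analysis of the Simes test by \citet{BY01}. Convexity controls the error, provided that the radius changes by a relative amount $O(n^{-1/2})$. It remains to add up the resulting short windows of radii without paying for their number. We do this by charging irregular rays to an entropy that is monotone under the heat flow, and by absorbing the other rays in an iteration of good-$\lambda$ type \citep{BG70}.

The results are stated in Section~\ref{sec:results}. Section~\ref{sec:single} treats a single window, and Section~\ref{sec:combine} combines the windows. Supporting estimates are proved in Appendix~\ref{app}.

\subsection{Definitions and notation}

We write $a\lesssim b$ if $a\le Cb$ for an absolute constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$. The volume of the unit ball is $V_n$, and $U_r$ is the uniform distribution on the centred sphere of radius $r$. The vector $G$ is standard Gaussian in $\R^n$, $p_t$ is the density of $\sqrt t\,G$, and $P_tf=p_t*f$.

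In all proofs, $f$ is non-negative, bounded, compactly supported and non-zero. The general statements follow by applying them to a sequence increasing to $|f|$ and using Fatou's lemma. We set $u_t=P_tf$ and
\[
 \varphi(a)=\sqrt{1+a}-1,\qquad \psi(a)=\min(a,5),\qquad \Phi(t)=\int\varphi(u_t)\dd x .
\]
Both $\varphi$ and $\psi$ are concave, and $0\le\Phi\le\|f\|_1/2$. We use the Hopf--Dunford--Schwartz maximal ergodic theorem \citep[Section VIII.7]{DS58} in the form
\begin{align}
 |\{\bar Pf>\lambda\}|\lesssim\|f\|_1/\lambda,\qquad \bar Pf=\sup_{T>0}\frac1T\int_0^Tu_t\dd t. \label{eq:hopf}
\end{align}

\section{Main results and an example}
\label{sec:results}
\subsection{Main results}

\begin{prop}
\label{prop:main}
There is an absolute constant $C$ such that, for all $n\ge1$, $f\in L^1(\R^n)$ and $\lambda>0$,
\begin{enumerate}[(i)]
 \item $|\{Mf>C\lambda,\ P^*f\le\lambda\}|\le C\|f\|_1/\lambda$;
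 \item $|\{\sup_{i\in\mathbb Z}M_{2^i}f>\lambda\}|\le C\|f\|_1/\lambda$.
\end{enumerate}
\end{prop}

\begin{cor}
\label{cor:log}
For all $n\ge 1$, $H_n\le B_n\lesssim H_n\lesssim\log(n+1)$.
\end{cor}

\begin{proof}
The density $p_t$ is a mixture of uniform densities on centred balls, so $P^*f\le Mf$ and $H_n\le B_n$. Proposition~\ref{prop:main}(i) gives $B_n\le C(H_n+C)$, and $H_n\ge1$ because $P^*f\ge|f|$ almost everywhere. The last inequality is the heat bound of \citet{SpSt26}, for which a proof is included as Lemma~\ref{lem:heat} of Appendix~\ref{app}.
\end{proof}

\subsection{Example: a point mass}

Replace $f$ by a unit mass at the origin. Then $Mf(x)=V_n^{-1}|x|^{-n}$ and $P^*f(x)=\{n/(2\pi e)\}^{n/2}|x|^{-n}$, so that $Mf/P^*f\sim\sqrt{\pi n}$ everywhere. No pointwise comparison can therefore give Corollary~\ref{cor:log}. The set in Proposition~\ref{prop:main}(i) has measure $\{1/C-O(n^{-1/2})\}/\lambda$, so the bound there has the correct order.

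\section{Conditioning on a single site}
\label{sec:single}

Since $B_n\le3^n$, in proving Proposition~\ref{prop:main} we may assume that $n$ exceeds a large absolute constant.

\subsection{Windows and rays}

Put $\eta=n^{-1/2}$. A window of radii is indexed by $w\in\R$, and consists of the radii $e^{w+\rho}$ with $|\rho|\le2\eta$. To it we attach
\[
 t=t(w)=e^{2w+8\eta}/n,\qquad u=u_{t(w)} .
\]
All radii in the window are at most $\sqrt{nt}$. Dependence on $w$ is usually suppressed. The sum of a non-negative quantity $g$ over windows is taken in the continuous form
\[
 \langle g\rangle=\eta^{-1}\int_\R g(w)\dd w .
\]

The density of $\log|\sqrt t\,G|-w$ is
\[
 q(\rho)=\frac{2(n/2)^{n/2}}{\Gamma(n/2)}\exp(ny-ne^{2y}/2),\qquad y=\rho-4\eta.
\]
Stirling's formula, with the inequality $e^{2y}\le1+2y+2y^2$ for $y\le0$, gives
\begin{align}
 q(\rho)\gtrsim1/\eta,\qquad|\rho|\le2\eta. \label{eq:q}
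\end{align}
Let $0<\delta\le1/64$ and $h=\delta\eta$. For an interval $J\subset[-2\eta,2\eta]$ of length $h$, let $\alpha_J$ be the density of $e^{w+\rho}\theta$, where $\rho$ is uniform on $J$ and, independently, $\theta\sim U_1$. Write $N_J=\alpha_J*f$. By~\eqref{eq:q},
\begin{align}
 \alpha_J\lesssim p_t/\delta,\qquad N_J\lesssim u/\delta. \label{eq:alpha}
\end{align}

A \emph{ray} is a pair $(v,\theta)$, and its points are $x(\rho)=v+e^{w+\rho}\theta$. Let $\Q$ be the product of $f(v)\dd v$, $U_1(\mathrm d\theta)$ and the law of an auxiliary variable $\xi$ that is uniform on $[0,1]$. Its total mass is $\|f\|_1$. We call $J=[c,c+h]$ \emph{admissible} if $J\subset[-\eta,3\eta/2]$. For such $J$, define inner and outer endpoints
\[
 X^-=x(c-h+\xi h),\qquad X^+=x(c+2h+\xi h).
\]
Under $\Q$ these have densities $N_{J^-}$ and $N_{J^+}$, where $J^-=J-h$ and $J^+=J+2h$. Finally, for a level $\lambda\in[1,3/2]$, let
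\[
 \cR_J=\{u(x(\rho))\le\lambda\mbox{ for some }\rho\in J\}.
\]

\subsection{A convex substitute for the ball}

Consider the probability densities
\[
 k_r(x)=c_nr^{-n-4}(r^2-|x|^2)_+^2,\qquad c_n=(n+2)(n+4)/(8V_n).
\]
If $r'=r(1+4/n)^{1/2}$ and $|x|\le r$, then $k_{r'}(x)\ge e^{-2}/(V_nr^n)$. Hence
\begin{align}
 M_rf\le e^2\,k_{r'}*f. \label{eq:dom}
\end{align}
We work with
\[
 Y(\sigma,x)=\{k_{\exp(w+\sigma)}*f(x)\}^{1/2},\qquad Y_I(x)=\max_{\sigma\in I}Y(\sigma,x).
\]
The function $Y$ is locally Lipschitz, and is continuously differentiable where it is positive.

Let $r=e^{w+\sigma}$ and $|\theta|=1$. Since $r^2+d^2-|x+d\theta-v|^2$ is affine in $d$, the norm of its positive part in $L^2(f(v)\dd v)$ is convex in $d$. Comparing the derivative at zero with a chord shows that, wherever $Y(\sigma,x)>0$ and for all $d>0$,
\begin{align}
 \theta\cdot\nabla_xY(\sigma,x)\le\frac{(1+d^2/r^2)^{(n+4)/4}\,Y(\sigma',x+d\theta)-Y(\sigma,x)}{d},\qquad \sigma'=\sigma+\tfrac12\log(1+d^2/r^2). \label{eq:convex}
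\end{align}

Sites well inside the ball are already controlled by $u$. Suppose that $\sigma\in[0,2\eta]$ and $|x|\le re^{-\eta}$. Then $k_r(x)\lesssim n^2/(V_nr^n)$, whilst~\eqref{eq:q} at $\rho=\sigma-\eta$ gives $p_t(x)\gtrsim n^{-1/2}e^{\sqrt n}/(V_nr^n)$. As $n$ is large,
\begin{align}
 k_r(x)\le p_t(x),\qquad|x|\le re^{-\eta}. \label{eq:deep}
\end{align}

\subsection{Reweighting}

Let $Z>0$ be minus the logarithm of the length of a random vector with density $k_1$, so that $k_r$ is the density of the mixture $\E(U_{re^{-Z}})$. The next proposition is a version of~\eqref{eq:idea} integrated over levels.

\begin{prop}
\label{prop:single}
Let $I=[a,a+h]\subset[0,3\eta/2]$ and $I^*=[a,a+2h]$. For $\beta\ge2$, put $\beta'=\beta e^{-10\delta^2}$ and $\zeta(y)=(1/\beta-1/y)_+$, with $\zeta(0)=0$. Then
\[
 \int(Y_I-\beta)_+\I(u\le\lambda)\dd x\le2\,\E\left[\I(Z\le\eta)\int_{\cR_J}\Big\{\zeta(Y_I(X^-))+3\beta^{-2}\big(Y_{I^*}(X^+)-\beta'\big)_+\Big\}\dd\Q\right],
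\]
where $J=I-Z$, and $X^\pm$ are the endpoints associated with $J$.
\end{prop}

\begin{proof}
Take $\sigma_1>\dots>\sigma_p$ in $I$, and let $m_i(x)=\max_{l\le i}Y(\sigma_l,x)$, with $m_0=0$. By monotone convergence, it is enough to treat $m_p$ in place of $Y_I$ on the left-hand side.

We have $\zeta'(y)=y^{-2}$ for $y>\beta$, and $m_i=Y(\sigma_i,\cdot)$ wherever $m_i>m_{i-1}$. Therefore
\begin{align}
 (m_p-\beta)_+\le\sum_{i=1}^pY(\sigma_i,\cdot)^2\{\zeta(m_i)-\zeta(m_{i-1})\}. \label{eq:weights}
\end{align}
In a non-zero term, $Y(\sigma_i,x)^2\ge4$. If also $u(x)\le\lambda\le2$, then by~\eqref{eq:deep} at least half of $Y(\sigma_i,x)^2$ comes from the part $Z\le\eta$ of the mixture. Now integrate~\eqref{eq:weights} over $\{u\le\lambda\}$, using polar coordinates about the site $v$. With $x_i=x(\sigma_i-Z)$, this gives
\begin{align}
 \int(m_p-\beta)_+\I(u\le\lambda)\dd x\le2\,\E\left[\I(Z\le\eta)\int_{\cR_J}\sum_{i=1}^p\{\zeta(m_i(x_i))-\zeta(m_{i-1}(x_i))\}\dd\Q\right], \label{eq:polar}
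\end{align}
because the summands are non-negative and $u(x_i)\le\lambda$ implies $\cR_J$. Setting $x_{p+1}=X^-$, the sum equals
\begin{align}
 \zeta(m_p(X^-))+\sum_{i=1}^p\{\zeta(m_i(x_i))-\zeta(m_i(x_{i+1}))\}. \label{eq:tele}
\end{align}

Write $J=[c,c+h]$, so that $c\le a$, and let $\rho\in[c-h,c+h]$. Then $X^+=x(\rho)+d\theta$, where $he^{w+\rho}\le d\le5he^{w+a}$. For $\sigma\in I$, the factor $(1+d^2/r^2)^{(n+4)/4}$ in~\eqref{eq:convex} is thus at most $e^{10\delta^2}$, and $\sigma'\in I^*$. Consequently, for almost every such $\rho$,
\[
 \frac{\partial}{\partial\rho}\zeta\{Y(\sigma,x(\rho))\}\le\frac{\{e^{10\delta^2}Y_{I^*}(X^+)-\beta\}_+}{\beta^2h}.
\]
The same bound holds for $\zeta(m_i)$, which is a maximum of finitely many of these functions. The segments from $x_{i+1}$ to $x_i$ cover a range of $\rho$ of total length at most $2h$. The second term in~\eqref{eq:tele} is therefore at most $2e^{10\delta^2}\beta^{-2}(Y_{I^*}(X^+)-\beta')_+$. Substituting into~\eqref{eq:polar} completes the proof.
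\end{proof}

\subsection{Irregular endpoints}

If $u$ and $N_{J^\pm}$ are moderate at the endpoints, the right-hand side in Proposition~\ref{prop:single} resembles the left-hand side multiplied by $\beta^{-2}$. The following two results bound the total mass, over all windows, of the endpoints where this fails. Their proofs are in Appendix~\ref{app}.

\begin{prop}
\label{prop:rays}
For every admissible $J$ and $\lambda\in[1,3/2]$:
\begin{enumerate}[(i)]
 \item under the restriction of $\Q$ to $\cR_J$, the density of $X^+$ is $\lesssim\delta^{-1}$;
 \item $\big\langle\int_{\cR_J}\{u(X^+)^{1/2}-2\}_+\dd\Q\big\rangle\lesssim\delta^{-1}\|f\|_1$;
 \item $\big\langle\Q\{\cR_J,\ u(X^\pm)>\lambda e^{4\delta}\}\big\rangle\lesssim\delta^{-2}\|f\|_1$, for either sign.
\end{enumerate}
\end{prop}

\begin{prop}
\label{prop:annuli}
There is an absolute constant $C_1$ such that, for every interval $J\subset[-2\eta,2\eta]$ of length $h$,
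\[
 \big\langle\,|\{N_J>C_1,\ u\le2\}|\,\big\rangle\lesssim\delta^{-3}\|f\|_1 .
\]
\end{prop}

The powers of $\delta$ in these bounds are unimportant. What matters is that $C_1$, unlike the constant in~\eqref{eq:alpha}, does not grow as $\delta\to0$.

\section{Combining the windows}
\label{sec:combine}
\subsection{Iteration}

Let $\beta\ge4$, to be chosen below; until then, implied constants do not depend on $\beta$. For $j\ge0$, put $\delta_j=2^{-j-6}$ and $h_j=\delta_j\eta$, and define
\[
 \beta_0=\beta,\quad\beta_{j+1}=\beta_je^{-10\delta_j^2},\qquad\lambda_0=1,\quad\lambda_{j+1}=\lambda_je^{4\delta_j}.
\]
Then $\beta/2\le\beta_j\le\beta$ and $1\le\lambda_j\le3/2$. Let $\cI_j$ be the division of $[0,\eta+\sum_{i<j}h_i]$ into intervals of length $h_j$. It has at most $2/\delta_j$ members, all contained in $[0,3\eta/2]$. For $I\in\cI_j$, the interval $I^*$ is the union of four members of $\cI_{j+1}$, and each member of $\cI_{j+1}$ is used at most twice.

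Fix $K<\infty$, and let $\langle\cdot\rangle_K$ denote $\langle\cdot\rangle$ with the integral restricted to $|w|\le K$. Set
\[
 S_j(f)=\Big\langle\sum_{I\in\cI_j}\int(Y_I-\beta_j)_+\I(u\le\lambda_j)\dd x\Big\rangle_K,\qquad A_j=\sup_fS_j(f)/\|f\|_1 .
\]
By the remark on $I^*$,
\begin{align}
 \Big\langle\sum_{I\in\cI_j}\int(Y_{I^*}-\beta_{j+1})_+\I(u\le\lambda_{j+1})\dd x\Big\rangle_K\le2A_{j+1}\|f\|_1. \label{eq:next}
\end{align}
Moreover $(Y_I-\beta_j)_+\le Y_I^2$, and all the kernels involved are bounded by $c_ne^{-nw}\I(|x|\le e^{w+2\eta})$. This gives the crude estimate
\begin{align}
 A_j\le C(n,K)\,2^j. \label{eq:crude}
\end{align}

\begin{prop}
\label{prop:iterate}
There is an absolute constant $C_2$ such that $A_j\le C_2\beta^{-2}A_{j+1}+C_2\beta^3\delta_j^{-6}$ for all $j\ge 0$.
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:single} to each $I\in\cI_j$, with parameters $\delta=\delta_j$, $\beta_j$ and $\lambda_j$. Sum over $I$ and apply $\langle\cdot\rangle_K$. It suffices to bound the result uniformly over fixed values $Z\in[0,\eta]$, for which every $J=I-Z$ is admissible.

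Call an endpoint $X^\pm$ \emph{regular} if $u(X^\pm)\le\lambda_{j+1}$ and $N_{J^\pm}(X^\pm)\le C_1$. Since $\zeta(y)\le\beta_j^{-2}(y-\beta_j)_+$ and $X^\pm$ has density $N_{J^\pm}$, inequality~\eqref{eq:next} shows that the regular endpoints contribute $\lesssim\beta^{-2}A_{j+1}\|f\|_1$.

By~\eqref{eq:alpha}, $N_{J^\pm}\lesssim1/\delta$ on $\{u\le2\}$. Propositions~\ref{prop:rays}(iii) and~\ref{prop:annuli} therefore give, for each $I$,
\begin{align}
 \langle\Q(\cR_J,\ X^\pm\mbox{ is irregular})\rangle\lesssim\delta^{-4}\|f\|_1. \label{eq:irr}
\end{align}
As $\zeta\le1$, the irregular inner endpoints contribute $\lesssim\delta^{-5}\|f\|_1$ in total.

At an irregular outer endpoint, the integrand is at most $Y_{I^*}(X^+)$. Let $L=\beta^2/\delta$ and $L_i=2^iL$. Then, pointwise,
\begin{align}
 Y_{I^*}\le2\beta L+4\beta u^{1/2}+\sum_{i\ge0}4\beta L_i\,\I(Y_{I^*}>2\beta L_i,\ u\le L_i^2). \label{eq:split}
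\end{align}
Indeed, if $Y_{I^*}$ exceeds both of the first two terms, choose $i$ with $2\beta L_i<Y_{I^*}\le4\beta L_i$; then $u\le L_i^2$. By~\eqref{eq:irr} and Proposition~\ref{prop:rays}(ii), the first two terms of~\eqref{eq:split} contribute $\lesssim\beta L\delta^{-5}\|f\|_1=\beta^3\delta^{-6}\|f\|_1$.

For the remaining terms, apply~\eqref{eq:next} to $f/L_i^2$, which yields
\[
 \Big\langle\sum_{I\in\cI_j}\beta\,|\{Y_{I^*}>2\beta L_i,\ u\le L_i^2\}|\Big\rangle_K\le2A_{j+1}\|f\|_1/L_i^2.
\]
By Proposition~\ref{prop:rays}(i), their contribution is $\lesssim\delta^{-1}A_{j+1}\|f\|_1\sum_iL_i^{-1}\lesssim\beta^{-2}A_{j+1}\|f\|_1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}

Choose the absolute constant $\beta\ge4$ so that $C_2\beta^{-2}\le2^{-7}$. Iterating Proposition~\ref{prop:iterate} gives
\[
 A_0\le2^{-7j}A_j+2^{36}C_2\beta^3\sum_{i<j}2^{-i}.
\]
The first term tends to zero by~\eqref{eq:crude}, so $A_0\lesssim1$, uniformly in $n$ and $K$. Letting $K\to\infty$,
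\[
 \big\langle\,|\{Y_{[0,\eta]}>2\beta,\ u\le1\}|\,\big\rangle\lesssim\|f\|_1.
\]
By Fubini's theorem and Markov's inequality, there is thus a set $E$ with $|E|\lesssim\|f\|_1$ such that, for all $x\notin E$ and $r>0$,
\begin{align}
 u_{t(w)}(x)\le1\mbox{ for at least half of the }w\in[\log r-\eta,\log r]\quad\Longrightarrow\quad k_r*f(x)\le4\beta^2. \label{eq:local}
\end{align}
Together with~\eqref{eq:dom}, this shows that $\{Mf>4e^2\beta^2,\ P^*f\le1\}\subset E$. Part~(i) follows by homogeneity.

For part~(ii), put $r_i=2^i(1+4/n)^{1/2}$ and $t_i(y)=t(\log r_i-y)$ for $y\in[0,\eta]$, so that $t_i(y)=4^it_0(y)$. Since $P_s\psi(u_t)\le u_{t+s}$, we have
\begin{align}
 \psi(u_t)\le2\bar Pf+D_t,\qquad D_t=\Big|\frac1t\int_0^t\{\psi(u_t)-P_s\psi(u_t)\}\dd s\Big|. \label{eq:Dt}
\end{align}
Lemma~\ref{lem:energy} of Appendix~\ref{app} gives $\|D_t\|_2^2\lesssim\Phi(2t)-\Phi(t)$. For fixed $y$ the intervals $[t_i(y),2t_i(y)]$ are disjoint. Hence the function
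\[
 D=\Big\{\sum_{i\in\mathbb Z}\eta^{-1}\int_0^\eta D_{t_i(y)}^2\dd y\Big\}^{1/2}
\]
satisfies $\|D\|_2^2\lesssim\|f\|_1$. By this and~\eqref{eq:hopf}, the set $E\cup\{\bar Pf>1/8\}\cup\{D>1/4\}$ has measure $\lesssim\|f\|_1$.

Outside this set, \eqref{eq:Dt} shows that the mean of $\psi(u_{t_i(y)})$ over $y\in[0,\eta]$ is at most $1/2$ for every $i$. The hypothesis of~\eqref{eq:local} then holds at every $r_i$, and~\eqref{eq:dom} gives $\sup_iM_{2^i}f\le4e^2\beta^2$. Homogeneity completes the proof. \qed

\section{Discussion}

At the weak-type endpoint, the sharp boundary of the Euclidean ball costs only an absolute factor relative to the Gaussian kernel. In particular, the polynomial growth known for cubes does not occur for balls. Any improved upper bound for $H_n$ now transfers to $B_n$, and any counterexample for balls would also be one for the heat semigroup. The absolute constants in our argument are very large, and we have not tried to reduce them.

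The main limitation lies in~\eqref{eq:convex}. Its multiplicative error is $\exp\{O(nd^2/r^2)\}$, which is bounded only over relative changes in radius of order $n^{-1/2}$. At the other extreme, changes of order one are handled by the ergodic theorem, as in the dyadic case. The remaining logarithm is the price of the scales in between. The $L^1$ maximal inequality can fail for powers of a self-adjoint Markov operator \citep{Ornstein68}, which suggests that removing this logarithm would require further properties specific to the Gaussian kernel.

\appendix
\section{Additional results and proofs}
\label{app}

We begin with the properties of $\Phi$. For $a,b\ge0$, let
\[
 \Lambda(a,b)=\varphi(b)+\varphi'(b)(a-b)-\varphi(a)=\frac{(\sqrt{1+a}-\sqrt{1+b})^2}{2\sqrt{1+b}}.
\]

\begin{lemma}
\label{lem:energy}
We have $\Phi'(t)=\frac18\int|\nabla u_t|^2(1+u_t)^{-3/2}\dd x$. Further, for integrable $g\ge0$ and $s>0$,
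\begin{align}
 \|\psi(g)-P_s\psi(g)\|_2^2\lesssim\iint p_s(x-y)\Lambda\{g(y),P_sg(x)\}\dd y\dd x=\int\varphi(P_sg)\dd x-\int\varphi(g)\dd x. \label{eq:gap}
\end{align}
\end{lemma}

\begin{proof}
The formula for $\Phi'$ follows from the heat equation and integration by parts. The equality in~\eqref{eq:gap} holds because the linear term of $\Lambda$ integrates to zero in $y$.

Let $F=\psi(g)$. The Fourier multiplier $m$ of $P_s$ takes values in $[0,1]$, so $(1-m)^2\le1-m^2$. Therefore
\[
 \|F-P_sF\|_2^2\le\int\{P_s(F^2)-(P_sF)^2\}\dd x\le\iint p_s(x-y)\{\psi(g(y))-\psi(P_sg(x))\}^2\dd y\dd x,
\]
the second step because a variance is at most the mean squared deviation from any constant. It remains to check that $\{\psi(a)-\psi(b)\}^2\lesssim\Lambda(a,b)$. For $b\le23$ this holds since $\psi(a)$ is a Lipschitz function of $\sqrt{1+a}$. For $b>23$, either $a\ge5$ and the left-hand side vanishes, or $\sqrt{1+a}\le\sqrt{1+b}/2$ and $\Lambda(a,b)\ge1/8$.
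\end{proof}

Since $\Phi$ is increasing and $\mathrm dw=\mathrm dt/(2t)$, we have
\begin{align}
 \langle\eta t\Phi'(t)\rangle\lesssim\|f\|_1,\qquad\langle\Phi(t)-\Phi(te^{-8h})\rangle\lesssim\delta\|f\|_1. \label{eq:budget}
\end{align}

The next lemma shows that $u$ can fall substantially in the direction of only a small share of the sites. For $y\in\R^n$, let
\[
 \pi_y(\mathrm dv)=f(v)p_t(y-v)\dd v/u(y),\qquad\kappa_y(v)=(y-v)\cdot\nabla\log u(y).
\]
Let $\cD(y)$ be the set of $v$ for which the segment from $y$ to $v$ contains a point $x$ with $|x-y|\le3\delta\sqrt t$ and $u(x)\le\lambda$.

\begin{lemma}
\label{lem:descent}
Let $1\le\lambda\le3/2$. For every $y$, $u(y)\,\pi_y\{\cD(y)\}\lesssim1$. If $u(y)>\lambda e^\delta$, then $\kappa_y>0$ on $\cD(y)$ and
\[
 u(y)\int_{\cD(y)}\kappa_y\dd\pi_y\lesssim\delta^{-1}\,t|\nabla\log u(y)|^2 .
\]
\end{lemma}

\begin{proof}
Put $\ell=\log\{u(y)/\lambda\}-5\delta^2$. For a set $B$ with $\pi_y(B)>0$, let $\mu_B$ be the mean of $v-y$ under $\pi_y(\cdot\mid B)$. By Jensen's inequality, for all $z\in\R^n$,
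\[
 \frac{u(y+z)}{u(y)}=e^{-|z|^2/(2t)}\int e^{z\cdot(v-y)/t}\,\pi_y(\mathrm dv)\ge\pi_y(B)\,e^{z\cdot\mu_B/t-|z|^2/(2t)}.
\]
For $v\in\cD(y)$, take $z=\tau_v(v-y)$, where $\tau_v\in[0,1]$ and $y+z$ is a point as in the definition of $\cD(y)$. We obtain
\begin{align}
 \log\pi_y(B)+\tau_v(v-y)\cdot\mu_B/t\le-\ell. \label{eq:jensen}
\end{align}
The mean of $(v-y)\cdot\mu_B$ over $B$ is $|\mu_B|^2$. So if $B\subset\cD(y)$, there is some $v\in B$ for which~\eqref{eq:jensen} gives
\begin{align}
 \pi_y(B)\le\exp(-\ell-\tau_v|\mu_B|^2/t). \label{eq:share}
\end{align}
Taking $B=\cD(y)$ proves the first assertion.

Now suppose that $u(y)>\lambda e^\delta$, so that $\ell\ge\delta/2$. Since $\mu_{\R^n}=t\nabla\log u(y)$, inequality~\eqref{eq:jensen} with $B=\R^n$ gives $\tau_v\kappa_y(v)\ge\ell$ for all $v\in\cD(y)$. In particular $\kappa_y>0$ there, and we may assume that $\mathcal E=t|\nabla\log u(y)|^2$ is positive.

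For $i\in\mathbb Z$, let $B=\cD(y)\cap\{2^i\le\kappa_y<2^{i+1}\}$, and suppose that $\pi_y(B)>0$. On $B$ we have $\tau_v\ge\ell2^{-i-1}$. Also $-\mu_B\cdot\nabla\log u(y)\ge2^i$, so that $|\mu_B|^2/t\ge4^i/\mathcal E$. Thus~\eqref{eq:share} yields
\[
 \int_{\cD(y)}\kappa_y\dd\pi_y\le e^{-\ell}\sum_{i\in\mathbb Z}2^{i+1}\exp(-\ell2^{i-1}/\mathcal E)\lesssim e^{-\ell}\mathcal E/\ell\lesssim\frac{\mathcal E}{\delta\,u(y)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rays}]
Write $J=[c,c+h]$. For a ray in $\cR_J$, choose $\rho_0\in J$ with $u(x(\rho_0))\le\lambda$. Radii in the window are at most $\sqrt{nt}$, so $|x(\rho)-x(\rho_0)|\le3\delta\sqrt t$ for all $\rho\in[c-2h,c+3h]$. In particular,
\begin{align}
 v\in\cD(x(\rho)),\qquad\rho_0\le\rho\le c+3h. \label{eq:inD}
\end{align}

(i). By~\eqref{eq:alpha} and~\eqref{eq:inD}, the density at $y$ is $\lesssim\delta^{-1}u(y)\pi_y\{\cD(y)\}$. Apply Lemma~\ref{lem:descent}.

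(ii). Let $u^+=\max_{\rho\in J^+}u(x(\rho))$. The derivative of $\log u(x(\rho))$ in $\rho$ is $\kappa_{x(\rho)}(v)$. So on $\cR_J$, writing $y=x(\rho)$ and using~\eqref{eq:inD},
\[
 \big(\sqrt{u^+}-\sqrt{\lambda e^\delta}\big)_+\le\frac12\int_c^{c+3h}\I\{u(y)>\lambda e^\delta,\ v\in\cD(y)\}\,u(y)^{1/2}\kappa_y(v)\dd\rho.
\]
By~\eqref{eq:q}, the image of $\mathrm d\Q\dd\rho$ in the variables $(v,y)$ is $\lesssim\eta f(v)p_t(y-v)\dd v\dd y$. Lemmas~\ref{lem:energy} and~\ref{lem:descent} then give
\[
 \int_{\cR_J}\big(\sqrt{u^+}-\sqrt{\lambda e^\delta}\big)_+\dd\Q\lesssim\frac{\eta t}{\delta}\int_{\{u>1\}}u^{1/2}|\nabla\log u|^2\dd y\lesssim\delta^{-1}\eta t\Phi'(t).
\]
With~\eqref{eq:budget}, this proves~(ii). By Markov's inequality, it also shows that
\begin{align}
 \langle\Q(\cR_J,\ u^+>\lambda e^{2\delta})\rangle\lesssim\delta^{-2}\|f\|_1. \label{eq:out}
\end{align}

(iii). The assertion for $X^+$ follows from~\eqref{eq:out}. For $X^-$, it remains to consider
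\[
 \cR'=\cR_J\cap\{u^+\le\lambda e^{2\delta},\ u(X^-)>\lambda e^{4\delta}\}.
\]
If $\rho\in[c-2h,c-h]$, then $X^-$ lies between $x(\rho)$ and $x(\rho_0)$. The function $\log u(x)+|x|^2/(2t)$ is convex, being the logarithm of a Laplace transform. Hence
\[
 \log u(X^-)\le\max\{\log u(x(\rho)),\log\lambda\}+9\delta^2/8 .
\]
On $\cR'$ this forces $u(x(\rho))\ge\lambda e^{3\delta}$. Thus on $\cR'$, for every $\rho\in J^+$, we have both $u(x(\rho))\le\lambda e^{2\delta}$ and $u(x(\rho-4h))\ge\lambda e^{3\delta}$.

We now replace this step along the ray by two Gaussian steps. Let $\gamma=e^{-4h}$ and $t'=\gamma^2t$, and let $\Q'$ be the product of $f(v)\dd v$ and the laws of independent standard Gaussian vectors $G$ and $G'$. Define
\[
 W=v+\sqrt t\,G,\qquad W'=v+\sqrt{t'}\,G,\qquad W''=W'+\sqrt{t-t'}\,G'.
\]
The length and direction of $G$ are independent, and $\log|\sqrt t\,G|-w\in J^+$ with probability $\gtrsim\delta$, by~\eqref{eq:q}. Therefore
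\begin{align}
 \Q(\cR')\lesssim\delta^{-1}\,\Q'\{u(W)\le\lambda e^{2\delta},\ u(W')\ge\lambda e^{3\delta}\}. \label{eq:gauss}
\end{align}
Let $F=\psi(u)$, so that $\int(1+u)|\nabla F|^2\dd x\lesssim\Phi'(t)$. On the event in~\eqref{eq:gauss}, $F(W')-F(W)\ge\delta$ and $F(W)\le2-\delta$. At least one of the following three events therefore occurs.
\begin{enumerate}[(a)]
 \item $|F(W'')-F(W)|\ge\delta/2$. Given $v$, the vectors $W$ and $W''$ have the same Gaussian law, with correlation $\gamma$. Expanding in Hermite polynomials and using $1-\gamma^i\le i(1-\gamma)$ gives
 \[
  \int\{F(W'')-F(W)\}^2\dd\Q'\le2(1-\gamma)t\int u|\nabla F|^2\dd x.
 \]
 This event therefore has mass $\lesssim\delta^{-2}ht\Phi'(t)$.
 \item $|F(W'')-F(W')|\ge\delta/2$ and $u_{t'}(W')\le3$. The density of $W'$ is $u_{t'}$. By Plancherel's theorem, the mass of this event is at most
 \[
  12\delta^{-2}\,\E\|F(\cdot+\sqrt{t-t'}\,G')-F\|_2^2\le12\delta^{-2}(t-t')\|\nabla F\|_2^2\lesssim\delta^{-2}ht\Phi'(t).
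 \]
 \item $u(W'')\le2$ and $u_{t'}(W')>3$. The density of $(W',W'')$ at $(y,x)$ is $u_{t'}(y)p_{t-t'}(x-y)$, and $\Lambda(a,b)\gtrsim a$ when $a>3$ and $b\le2$. By the equality in~\eqref{eq:gap}, this event has mass $\lesssim\Phi(t)-\Phi(t')$.
\end{enumerate}
Adding these bounds, and using~\eqref{eq:budget} with $h=\delta\eta$, we obtain $\langle\Q(\cR')\rangle\lesssim\delta^{-2}\|f\|_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:annuli}]
Write $J=[c,c+h]$ and $s=e^{2(w+c)}/n$, so that $e^{4\eta}\le t/s\le e^{12\eta}$. For $b\in\mathbb Z$ let $s_b=(1+\delta^2)^b$, and say that $w$ lies in block $b$ if $s_{b+1}\le s<s_{b+2}$. Within this block, put
\[
 R=\sqrt{ns_b},\qquad\tau=s-s_b\in[\delta^2s_b,3\delta^2s_b].
\]
We compare all the windows of the block with a single heat flow,
\[
 g_a=U_R*u_a,\qquad\Psi(a)=\int\varphi(g_a)\dd x,\qquad a>0.
\]
By Jensen's inequality, $\Psi$ is increasing and $\Psi\ge\Phi$.

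We first show that $N_J\lesssim g_\tau$. A vector with law $U_R*p_\tau$ has squared length distributed as $(R+\sqrt\tau G_1)^2+\tau\chi$, where $G_1$ is standard normal and $\chi\sim\chi^2_{n-1}$ is independent of it. With probability at least $1/2$, $|\chi-n|\le3\sqrt n$. For such $\chi$ and for $\rho\in J$, the length equals $e^{w+\rho}$ when
\[
 R+\sqrt\tau G_1=(e^{2(w+\rho)}-\tau\chi)^{1/2}=R\{1+O(h)\};
\]
here we used $e^{2(w+c)}=R^2+n\tau$ and $\tau\sqrt n\lesssim hR^2$. Since $\sqrt\tau\asymp hR$, this solution has $|G_1|\lesssim1$ and $\mathrm dG_1/\mathrm d\rho\asymp1/h$. The logarithm of the length thus has density $\gtrsim1/h$ on $w+J$. Both kernels are radial, so $\alpha_J\lesssim U_R*p_\tau$. Fix $C_1$ so that $N_J>C_1$ implies $g_\tau>5$.

Next, let $T$ be the time at which standard Brownian motion started from the origin reaches the sphere of radius $R$. The standard moment formulae are $\E(T)=s_b$ and $\mathrm{Var}(T)=2s_b^2/(n+2)$. Hence $\Omega=\{|T-s_b|\le2\eta s_b\}$ has probability at least $1/2$. The exit point is uniform and independent of $T$, so the strong Markov property gives
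\begin{align}
 p_a\ge\E\{\I(\Omega)\,U_R*p_{a-T}\},\qquad a>(1+2\eta)s_b. \label{eq:markov}
\end{align}
On $\Omega$ we have $0<t-T-\tau\le\Delta$, where $\Delta=C\eta s_b$ for an absolute constant $C$. Define the operator $\Pi=\E(P_{t-T-\tau}\mid\Omega)$. By~\eqref{eq:markov} with $a=t$, $\Pi g_\tau\le2u$.

Let $F=\psi(g_\tau)$. On the set $\{N_J>C_1,\ u\le2\}$, we have $F=5$ and $\Pi F\le4$. The multiplier of $\Pi$ lies between that of $P_\Delta$ and one, so Lemma~\ref{lem:energy} gives
\[
 |\{N_J>C_1,\ u\le2\}|\le\|F-\Pi F\|_2^2\le\|F-P_\Delta F\|_2^2\lesssim\Psi(\tau+\Delta)-\Psi(\tau).
\]
Put $\tau_0=\delta^2s_b$. Throughout the block, $\mathrm d\tau/\mathrm dw=2s\ge2s_b$ and $\tau+\Delta\le\tau_0+s_b$. The block therefore contributes $\lesssim\Psi(\tau_0+s_b)-\Phi(\tau_0)$ to the required integral.

Finally, \eqref{eq:markov} with $a=3s_b$ shows that
\[
 u_{\tau_0+3s_b}=\E\{\I(\Omega)\,g_{\tau_0+3s_b-T}\}+\nu*u_{\tau_0},
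\]
where $\nu$ is a non-negative measure of mass $1-\P(\Omega)$. As $\varphi$ is concave and $T\le2s_b$ on $\Omega$,
\[
 \Phi(\tau_0+3s_b)\ge\P(\Omega)\Psi(\tau_0+s_b)+\{1-\P(\Omega)\}\Phi(\tau_0).
\]
The contribution of block $b$ is thus $\lesssim\Phi(4s_b)-\Phi(\delta^2s_b)$. Each point of $(0,\infty)$ belongs to $\lesssim\delta^{-2}\log(1/\delta)\le\delta^{-3}$ of the intervals $[\delta^2s_b,4s_b]$. Summing over $b$ completes the proof.
\end{proof}

The last lemma is the bound that we attribute to \citet{SpSt26}. We give a proof so that Corollary~\ref{cor:log} is self-contained, and claim no novelty for it.

\begin{lemma}
\label{lem:heat}
For all $n\ge1$, $H_n\lesssim\log(n+1)$.
\end{lemma}

\begin{proof}
Let $F_s=\psi(u_s)$, and set
\[
 \mathcal G(x)=\iint_{0<s<s'}\frac{\{F_s(x)-F_{s'}(x)\}_+^2}{(s'-s)^2}\dd s\dd s'.
\]
Concavity gives $F_s-F_{s'}\le F_s-P_{s'-s}F_s$, and Plancherel's theorem gives $\int_0^\infty\|F_s-P_aF_s\|_2^2\,a^{-2}\dd a\lesssim\|\nabla F_s\|_2^2$. By Lemma~\ref{lem:energy}, $\int\mathcal G\dd x\lesssim\int_0^\infty\Phi'(s)\dd s\le\|f\|_1$.

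Suppose that $\bar Pf(x)\le1$ and that $u_t(x)>9$ for some $t>0$. Put $N=\lceil\log_2n\rceil+2$. For $1\le i\le N$, let $m_i$ be the mean of $F_s(x)$ over $s\in T_i=[t+2^{-i}t,\,t+2^{1-i}t]$. Then $m_1\le2\bar Pf(x)\le2$. Since $s^{n/2}u_s(x)$ increases with $s$, we have $u_s(x)>9e^{-1/2}>5$ on $T_N$, and so $m_N=5$.

By Jensen's inequality, $(m_{i+1}-m_i)_+^2$ is bounded by an absolute multiple of the part of $\mathcal G(x)$ coming from $T_{i+1}\times T_i$. The Cauchy--Schwarz inequality now gives
\[
 9\le\Big\{\sum_{i<N}(m_{i+1}-m_i)_+\Big\}^2\lesssim N\mathcal G(x).
\]
With~\eqref{eq:hopf}, this shows that $|\{P^*f>9\}|\lesssim N\|f\|_1$, and the result follows by homogeneity.
\end{proof}

\end{document}
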